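# The optimal Cheeger inequality of every order for graphons and graphings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khetan and Mj proved $h^2/8\le\lambda\le 2h$ for graphons and graphings. Let $h_k$ be the $k$-way Cheeger constant and $\lambda_k$ the $k$-th min–max value of the Laplacian. We prove that for all $2\le k\le l$,
$$\frac{\lambda_k}{2}\le h_k\le C\big(l-k+\sqrt{\log k}\big)\frac{\lambda_k}{\sqrt{\lambda_l}},$$
and that the factor $l-k+\sqrt{\log k}$ is optimal for every pair $(k,l)$. The term $\sqrt{\log k}$ can be deleted once $\lambda_l/\lambda_k$ exceeds an absolute constant. We also find exactly $k$ disjoint sets with Dirichlet eigenvalue $O(\lambda_k\log k)$, which is again optimal. These results are new even for finite graphs.

## 1. Introduction

### Setting

Let $X$ be a measurable space and $\eta$ a finite symmetric measure on $X\times X$ with marginal $\nu$. All sets and functions are measurable, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\nu)$.

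For a graphon $W$, take $d\eta=W\,dx\,dy$. For a graphing, take $\eta$ to be the edge measure. In both cases $\nu$ is the volume used in [KM]. Finite weighted graphs and reversible Markov chains are also included.

For a scalar- or vector-valued function $F$ and a non-null set $A$, put
$$\mathcal E(F)=\frac12\iint|F(x)-F(y)|^2\,d\eta,\qquad \phi(A)=\frac{\eta(A\times A^c)}{\nu(A)}.$$
Let $L^2(\Omega)$ consist of the functions in $L^2(\nu)$ that vanish outside $\Omega$. Define
$$\lambda_k(\Omega)=\inf_{\substack{E\subset L^2(\Omega)\\ \dim E=k}}\ \max_{0\ne f\in E}\frac{\mathcal E(f)}{\|f\|^2},$$
with $\inf\emptyset=\infty$. Write $\lambda_k=\lambda_k(X)$, and write $\lambda(\Omega)=\lambda_1(\Omega)$ for the *Dirichlet eigenvalue* of $\Omega$. Finally, let
$$h_k=\inf\max_{i\le k}\phi(A_i),\qquad \Lambda_k=\inf\max_{i\le k}\lambda(A_i),$$
where both infima run over disjoint non-null sets $A_1,\dots,A_k$.

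For a connected graphon or graphing, $h_2$ is the Cheeger constant of [KM] and $\lambda_2$ is the bottom of the spectrum. The main theorem of [KM] is
$$h_2^2/8\le\lambda_2\le 2h_2. \tag{1}$$

### Best previous results

* **Order two.** The bound $h_2\le\sqrt{2\lambda_2}$ is classical. For general state spaces see Lawler and Sokal [LS].
* **Higher order.** For finite graphs, Lee, Oveis Gharan and Trevisan [LOT] proved $h_k\le Ck^2\sqrt{\lambda_k}$. Miclo [M2] obtained a polynomial bound for Markov operators, and Pokharanakar [P] proved $h_k\le Ck^{3.5}\sqrt{\lambda_k}$ for graphons. Li [Li] recently proved the sharp bound $h_k\le C\sqrt{\lambda_k\log k}$ for finite graphs, improving a bound of Lau with the factor $(\log k)^{3/2}$.
* **Using a later eigenvalue.** For finite graphs, Kwok, Lau, Lee, Oveis Gharan and Trevisan [KLLOT] proved
$$h_2\le Cl\,\frac{\lambda_2}{\sqrt{\lambda_l}},\qquad h_k\le Clk^6\,\frac{\lambda_k}{\sqrt{\lambda_l}}\quad(l>k).$$
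* **Dirichlet eigenvalues.** Miclo [M1] conjectured that $\Lambda_k/\lambda_k$ is bounded in terms of $k$. The bound $Ck^6$ is proved in [LOT], and $Ck^7$ for graphons in [P]. Earlier work of Li, described in [Li, §1], gives disjointly supported functions with a non-sharp polylogarithmic loss, which can replace $k^6$ above. The sharp theorem of [Li] concerns $h_k$ only.

### New results

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line, and $K$ is a fixed absolute constant. In Theorems 1 and 2, $(X,\eta)$ is arbitrary, $2\le k\le l$, and $\dim L^2(\nu)\ge l$.

**Theorem 1.** *If $\lambda_l>0$, then*
$$\frac{\lambda_k}2\le h_k\le C\big(l-k+\sqrt{\log k}\big)\frac{\lambda_k}{\sqrt{\lambda_l}}. \tag{2}$$
*If $\lambda_l>K\lambda_k$, then $h_k\le C(l-k)\lambda_k/\sqrt{\lambda_l}$.*

**Theorem 2.** *We have*
$$\lambda_k/2\le\Lambda_k\le C\lambda_k\log k .$$
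*If $\lambda_l>K\lambda_k$, then $\Lambda_k\le C\lambda_k\log(l-k+1)$.*

**Theorem 3.** *For every $2\le k\le l$ there are a connected graphon and a connected graphing with $\lambda_k>0$ and*
$$h_k\ge c\big(l-k+\sqrt{\log k}\big)\lambda_k/\sqrt{\lambda_l}.$$
*For every $k\ge2$ there are also examples of both kinds with $\Lambda_k\ge c\lambda_k\log k>0$.*

The cases $l=k$ and $k=2$ of (2) extend the sharp theorems of [Li] and [KLLOT] to graph limits. The following are new, even for finite graphs.

1. Inequality (2) replaces the factor $lk^6$, or $l\,\mathrm{polylog}\,k$, by the optimal function of $(k,l)$.
2. Theorem 2 gives the optimal order in Miclo's conjecture. It implies Li's theorem, because $h_k\le\sqrt{2\Lambda_k}$.
3. A constant eigengap removes all dependence on $k$:
$$\lambda_{k+1}>K\lambda_k\quad\Longrightarrow\quad \Lambda_k\le C\lambda_k\ \text{ and }\ h_k\le C\lambda_k/\sqrt{\lambda_{k+1}}.$$

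We do not optimize $C$ or $K$. For direct comparison with (1), we also record explicit constants at $k=2$.

**Proposition 4.** *For every $l\ge2$ with $0<\lambda_l<\infty$,*
$$\max\Big\{\frac{h_2^2}{2},\ \frac{h_2}{(l-1)(1+\sqrt{8/\lambda_l})}\Big\}\le\lambda_2\le2h_2 .$$

The first lower bound is the classical one. The second is an explicit version of the bound in [KLLOT].

### Method

Random rounding of the spectral embedding, as in [LOT, LRTV], produces slightly fewer than $k$ sets. To recover the loss, we first remove a largest family of *atoms*. These are sets of small Dirichlet eigenvalue that cannot be split in two. In the region that remains, the eigenvalue counting function must grow by a definite factor, and this surplus pays for the loss in rounding. A related distinction, between sets counted once and sets counted twice, appears in the last step of [Li].

## 2. Preliminaries

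Let $N_\Omega(s)=\#\{j:\lambda_j(\Omega)<s\}$. By the min–max principle, this is the rank of the spectral projection for $[0,s)$ of the operator on $L^2(\Omega)$ that represents $\mathcal E$. Note that $\mathcal E(f)\le2\|f\|^2$.

If $\Phi$ is $M$-Lipschitz, then $\mathcal E(\Phi\circ F)\le M^2\mathcal E(F)$. In particular, if $\lambda(\Omega)<s$, there is a bounded $u\ge0$ in $L^2(\Omega)$ with $\|u\|=1$ and $\mathcal E(u)<s$.

**Disjoint supports.** Suppose the functions $f_i$ have disjoint supports. For each $(x,y)$, at most two of the differences $f_i(x)-f_i(y)$ are nonzero, so $\mathcal E(\sum f_i)\le2\sum\mathcal E(f_i)$. Hence
$$N_Y(2s)\ge\sum_iN_{\Omega_i}(s)\qquad\text{for disjoint }\Omega_i\subset Y. \tag{3}$$
Since $\lambda(A)\le\phi(A)$, this gives $\lambda_k/2\le\Lambda_k\le h_k$. These are the lower bounds in Theorems 1 and 2.

**Tensor square.** For $v\in\mathbb R^n$ put $T(v)=v\otimes v/|v|$, with $T(0)=0$. Then $|T(v)|=|v|$. If $v$ and $w$ make an angle $\alpha$, then
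$$|T(v)-T(w)|^2=(|v|-|w|)^2+2|v||w|(1-\cos^2\alpha)\le2|v-w|^2. \tag{4}$$

**Spectral embedding.** Suppose $N_Y(s)\ge n\ge1$. Choose $F=(f_1,\dots,f_n)$ with orthonormal components in $L^2(Y)$ and $\mathcal E(F)<sn$. Put $\theta=F/|F|$ where $F\neq0$. Let $\omega$ be the image of $|F|^2d\nu$ under $\theta$. Then
$$\omega(S^{n-1})=n,\qquad\int(z\cdot z')^2\,d\omega(z')=1\quad\text{for all }z\in S^{n-1}. \tag{5}$$

## 3. A structure theorem

Fix $\delta=10^{-5}$ and $\varepsilon=\delta/4$.

**Theorem 5.** *There is an absolute constant $C_0\ge1$ with the following property. For every $t>\lambda_k$ there is an integer $0\le r\le k$ such that, with $p=\lceil\varepsilon r\rceil$:*

1. *there are pairwise disjoint sets $B_1,\dots,B_{k-r},D_1,\dots,D_{r+p}$ with*
$$\lambda(B_i)<C_0t,\qquad\lambda(D_j)<C_0t\log(r+1);$$
2. *$\lambda_{k+p}<C_0t$.*

Throughout this section, fix $t>\lambda_k$ and set
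$$s=\frac{32t}{\varepsilon},\qquad a=1000s,\qquad b=10a,\qquad\kappa=\frac{t}{25b},\qquad L=\frac b{\kappa^2}.$$
Thus $\kappa$ is a small absolute constant, and $s,a,b,L$ are absolute multiples of $t$.

Call a set **indivisible** if it does not contain two disjoint sets that both have Dirichlet eigenvalue less than $L$. Subsets of an indivisible set are indivisible. An **atom** is an indivisible set $\Omega$ with $\lambda(\Omega)<a$.

### 3.1. Making sets disjoint

The first lemma has a pairwise hypothesis, yet its loss does not depend on the number of sets.

**Lemma 6.** *Suppose $\lambda(\Omega_i)<a$ for $1\le i\le m$, and $\lambda(\Omega_i\cap\Omega_j)\ge10a$ for $i\ne j$. Then there are disjoint sets $\Omega_i'\subset\Omega_i$ with $\lambda(\Omega_i')<10a$.*

*Proof.* We may assume $m\ge2$. Choose unit vectors $g_i\ge0$ in $L^2(\Omega_i)$ with $\mathcal E(g_i)<a$. For $\beta$ in the simplex $\{\beta_i\ge0,\ \sum\beta_i=1\}$, put $G=(\sqrt{\beta_i}\,g_i)_i$. Then $\|G\|=1$ and $\mathcal E(G)<a$.

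The entry $T(G)_{ij}$ is supported in $\Omega_i\cap\Omega_j$. By (4),
$$\sum_{i\ne j}\|T(G)_{ij}\|^2\le\frac{\mathcal E(T(G))}{10a}\le\frac15.$$
Let $M_1\ge M_2$ be the two largest coordinates of $G$ at each point. We have
$$\sum_iT(G)_{ii}^2=\sum_i G_i^4/|G|^2\le M_1^2.$$
Hence $\|M_1\|^2\ge4/5$, and so $\|M_2\|^2\le1/5$.

Define $w=(w_i)_i$ by $w_i=(G_i-\max_{j\ne i}G_j)_+$. These functions have disjoint supports, and
$$\|w\|=\|M_1-M_2\|\ge1/\sqrt5 .$$
The map $G\mapsto w$ is continuous. On each region where the order of the coordinates is fixed, it is linear with norm $\sqrt2$. It is therefore $\sqrt2$-Lipschitz, and
$$\mathcal E(w)<2a\le10a\|w\|^2 .$$

It follows that the continuous functions $y_i(\beta)=(10a\|w_i\|^2-\mathcal E(w_i))_+$ have no common zero. Also $y_i(\beta)=0$ when $\beta_i=0$. So $\beta\mapsto y/\sum_iy_i$ is a continuous self-map of the simplex that sends each face into itself. Such a map is onto, a standard consequence of Brouwer's theorem. Choose $\beta$ with every $y_i(\beta)>0$, and take $\Omega'_i=\{w_i>0\}$. ∎

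### 3.2. Removing indivisible sets

**Lemma 7.** *Let $\Omega_1,\dots,\Omega_m$ be disjoint indivisible sets with $\lambda(\Omega_i)<b$, and suppose $r=k-m\ge1$. There are sets $B_i\subset\Omega_i$ with $\lambda(B_i)<L$ such that $Y=X\setminus\bigcup_iB_i$ satisfies $N_Y(s)\ge(1-\varepsilon)r$.*

*Proof.* Choose unit vectors $u_i\ge0$ in $L^2(\Omega_i)$ with $\mathcal E(u_i)<b$. Since $t>\lambda_k$, there is an $r$-dimensional space $E$, orthogonal to every $u_i$, on which $\mathcal E(f)\le t\|f\|^2$. Let the components of $F=(f_1,\dots,f_r)$ be an orthonormal basis of $E$. Put
$$J_i=\{\beta\ge0:\ \lambda(\{\beta u_i>|F|\})\ge L\}.$$
Each $J_i$ contains $0$.

**Claim.** *If $\beta_i\in J_i$ for every $i$, then $\sum\beta_i^2\le16\kappa r$.*

Put $U_i=\beta_iu_i$ and $u=\sum U_i$. Then $\|u\|^2=\sum\beta_i^2$ and $\sum\mathcal E(U_i)\le b\|u\|^2$.

We use the following estimate twice. Suppose $z_i=\Phi_i(U_i,g)$, where $\Phi_i$ is $1$-Lipschitz in each variable and $\Phi_i(0,\cdot)=0$. At most two indices contribute at each pair $(x,y)$, so
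$$\sum_i\mathcal E(z_i)\le2\sum_i\mathcal E(U_i)+4\mathcal E(g).$$
If each $z_i$ is supported in a set of Dirichlet eigenvalue at least $L$, it follows that
$$\Big\|\sum_iz_i\Big\|^2=\sum_i\|z_i\|^2\le4\kappa^2\big(\|u\|^2+\mathcal E(g)/b\big). \tag{6}$$

First take $g=|F|$ and $z_i=(U_i-|F|)_+$. Since $\beta_i\in J_i$ and $\mathcal E(|F|)\le tr\le br$,
$$\|(u-|F|)_+\|\le2\kappa(\|u\|^2+r)^{1/2}. \tag{7}$$

Next let $f\in E$. By indivisibility, one of $\Omega_i\cap\{f>0\}$ and $\Omega_i\cap\{f<0\}$ has Dirichlet eigenvalue at least $L$. Let $f^{(i)}\in\{f_+,f_-\}$ be the corresponding part of $f$, and take $z_i=\min(U_i,f^{(i)})$.

Since $f\perp u_i$, we have $\langle U_i,|f|\rangle=2\langle U_i,f^{(i)}\rangle$. Pointwise, $U_if^{(i)}\le z_i\sqrt{u^2+f^2}$. Cauchy–Schwarz and (6) with $g=f$ give
$$\langle u,|f|\rangle\le4\kappa(\|u\|^2+\|f\|^2).$$
Apply this to $f=\gamma\cdot F$, where $\gamma$ is a standard Gaussian vector, and take expectations. We have $\mathbb E|f|=\sqrt{2/\pi}\,|F|$ and $\mathbb E\|f\|^2=r$, so
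$$\langle u,|F|\rangle\le6\kappa(\|u\|^2+r).$$
Together with (7), this yields
$$\|u\|^2\le\langle u,|F|\rangle+\langle u,(u-|F|)_+\rangle\le8\kappa(\|u\|^2+r).$$
Since $\kappa\le1/16$, the claim follows.

By the claim, we can choose $\beta_i>\sup J_i$ with $\sum\beta_i^2\le25\kappa r$. Put $B_i=\{\beta_iu_i>|F|\}$. Then $B_i\subset\Omega_i$ and $\lambda(B_i)<L$. With these $\beta_i$, set
$$u=\sum_i\beta_iu_i,\qquad F'=(|F|-u)_+\frac F{|F|},$$
where $F'=0$ if $F=0$. The function $F'$ vanishes outside $Y$, and $\|F-F'\|^2\le\|u\|^2\le25\kappa r$.

Since $u$ is the Euclidean length of $(\beta_iu_i)_i$, we have $\mathcal E(u)\le25\kappa br=tr$. The soft-thresholding map $(F,u)\mapsto F'$ is $1$-Lipschitz in each variable. Hence
$$\mathcal E(F')\le2\mathcal E(F)+2\mathcal E(u)\le4tr .$$

Consider the nonnegative quadratic form on $\mathbb R^r$ given by
$$v\mapsto\|v\cdot(F-F')\|^2+\mathcal E(v\cdot F')/s .$$
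Its trace is at most $25\kappa r+4tr/s\le\varepsilon r/4$. So at least $(1-\varepsilon)r$ of its eigenvalues are less than $1/4$. For nonzero $v$ in the span of the corresponding eigenvectors,
$$\|v\cdot F'\|>|v|/2,\qquad \mathcal E(v\cdot F')<s|v|^2/4<s\|v\cdot F'\|^2.$$
Thus $N_Y(s)\ge(1-\varepsilon)r$. ∎

### 3.3. Without atoms, the counting function grows

**Lemma 8.** *If $Y$ contains no atom and $N_Y(s)\ge n\ge1$, then $N_Y(2L)>(1+\delta)n$.*

*Proof.* Suppose not. Since $s/\delta\le2L$, the spectral projection $P$ on $L^2(Y)$ for $[0,s/\delta)$ has rank at most $(1+\delta)n$. Take $F,\theta,\omega$ as in (5). In this proof, double integrals are with respect to $d\omega(z)\,d\omega(z')$, and $\xi=z\cdot z'$.

Let $T_{ij}$ be the entries of $T(F)$, and define $Qf=\sum_{i,j}\langle f,T_{ij}\rangle T_{ij}$. This operator has trace $n$ and kernel $|F(x)||F(y)|(\theta(x)\cdot\theta(y))^2$. So $\|Q\|_{\rm HS}^2=\iint\xi^4$. By (4),
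$$\operatorname{tr}((1-P)Q)=\sum_{i,j}\|(1-P)T_{ij}\|^2\le\frac\delta s\,\mathcal E(T(F))\le2\delta n .$$
Therefore
$$(1-2\delta)n\le\operatorname{tr}(PQ)\le\sqrt{(1+\delta)n}\,\|Q\|_{\rm HS},$$
which gives $\iint\xi^4\ge(1-5\delta)n$. Since $\iint\xi^2=n$, Cauchy–Schwarz gives
$$\iint\xi^2\sqrt{1-\xi^2}\le\sqrt{5\delta}\,n. \tag{8}$$

Let $\chi(\xi)=(|\xi|-4\sqrt{1-\xi^2})_+$. Then
$$\xi^2\big(1-9\sqrt{1-\xi^2}\big)\le\chi(\xi)^2\le\xi^2.$$
The lower bound is trivial if $\sqrt{1-\xi^2}\ge1/9$. Otherwise $|\xi|\ge8/9$, and it follows by expanding the square.

For $z\in S^{n-1}$, put
$$g_z=|F|\,\chi(\theta\cdot z)=\big(|F\cdot z|-4|F-(F\cdot z)z|\big)_+ .$$
By (5) and (8),
$$\|g_z\|\le1,\qquad \int\|g_z\|^2d\omega(z)\ge(1-9\sqrt{5\delta})n\ge0.93n.$$

Each $g_z$ is a $\sqrt{17}$-Lipschitz function of $F$. Moreover $g_z(x)>0$ requires $(\theta(x)\cdot z)^2>16/17$. By (5), for fixed $x$ the set of such $z$ has $\omega$-measure at most $17/16$. Hence
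$$\int\mathcal E(g_z)\,d\omega(z)\le17\cdot2\cdot\tfrac{17}{16}\,\mathcal E(F)\le37sn .$$
The set $Z=\{z:\mathcal E(g_z)<a\|g_z\|^2\}$ therefore satisfies
$$\omega(Z)\ge\int_Z\|g_z\|^2d\omega\ge0.93n-37sn/a\ge0.89n .$$

Let $\alpha=\arctan(1/4)$, so that $\cos2\alpha=15/17$. Choose a maximal family of points $z_j\in Z$ whose lines make pairwise angles at least $2\alpha$. On $\{g_{z_j}>0\}$, the line of $F$ makes an angle less than $\alpha$ with that of $z_j$. These sets are therefore disjoint subsets of $Y$, each with Dirichlet eigenvalue less than $a$.

By maximality, the sets $\{z:|z\cdot z_j|>15/17\}$ cover $Z$. By (5), each has measure at most $(17/15)^2$. So the family has at least $0.89(15/17)^2n>2n/3$ members.

None of the sets $\{g_{z_j}>0\}$ is an atom. Each therefore contains two disjoint sets with Dirichlet eigenvalue less than $L$. By (3), $N_Y(2L)>4n/3$, a contradiction. ∎

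### 3.4. Rounding with a small loss

The next lemma combines Gaussian rounding, as in [LRTV], with exponential random shifts in the spirit of [MPX].

**Lemma 9.** *If $\sigma>0$ and $N_Y(\sigma)\ge n\ge1$, then $Y$ contains at least $(1-\varepsilon)n$ disjoint sets with Dirichlet eigenvalue less than $C\sigma\log(n+1)$.*

*Proof.* For $n=1$, take $Y$ itself. Let $n\ge2$, and take $F,\theta,\omega$ as in (5), with $\mathcal E(F)<\sigma n$. Put $\rho=\varepsilon/5$ and $q=\sqrt{8\log(n/\rho)}$.

Let $(\gamma_j,\xi_j)_j$ be a Poisson process on $\mathbb R^n\times\mathbb R$ with intensity $\mathcal N(0,I)(d\gamma)\,e^{-\xi}d\xi$. For $z\in S^{n-1}$, define scores and cutoffs by
$$Z_j(z)=\xi_j+q\,\gamma_j\cdot z-\frac{q^2}2,\qquad \psi_j(z)=\min\Big\{1,\frac1\rho\big(Z_j(z)-\max_{i\ne j}Z_i(z)\big)_+\Big\}.$$
For every $M$, the expected number of $j$ with $\xi_j+q|\gamma_j|\ge-M$ is finite. So almost surely only finitely many indices ever give one of the top three scores. The vector $\Psi=(\psi_j)_j$ is then Lipschitz, has at most one nonzero coordinate at each point, and satisfies $|\Psi|\le1$.

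For fixed $z$, a change of variables shows that the pairs $(\gamma_j,Z_j(z))$ form a Poisson process with intensity $\mathcal N(qz,I)(d\gamma)\,e^{-y}dy$. In particular, the vectors $\gamma_{(1)},\gamma_{(2)}$ attached to the top two scores are independent with law $\mathcal N(qz,I)$. We derive three estimates.

*Mass.* The numbers $e^{-Z_j(z)}$ form a rate-one Poisson process on $(0,\infty)$. The ratio of its first point to its second is uniform on $(0,1)$. So the gap between the top two scores is exponential with mean one, and
$$\mathbb E|\Psi(z)|^2\ge e^{-\rho}\ge1-\rho. \tag{9}$$

*Smoothness.* Move $z$ along a unit-speed geodesic. At each fixed time, the top three scores are almost surely distinct, and the speed of $\Psi$ is at most $(q/\rho)|(\gamma_{(1)}-\gamma_{(2)})\cdot\dot z|$. This has second moment $2q^2/\rho^2$. Geodesic distance is at most $\frac\pi2|z-z'|$, so Cauchy–Schwarz and Fubini give
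$$\mathbb E|\Psi(z)-\Psi(z')|^2\le5q^2\rho^{-2}|z-z'|^2. \tag{10}$$

*Separation.* Consider the event that the same index has the top score at $z$ and at $z'$. The law of its vector $\gamma$, restricted to this event, is dominated by both $\mathcal N(qz,I)$ and $\mathcal N(qz',I)$. The probability of the event is thus at most the integral of the geometric mean of these two densities. Hence
$$\mathbb E\sum_j\psi_j(z)^2\psi_j(z')^2\le e^{-q^2(1-z\cdot z')/4}\le(z\cdot z')^2+\frac\rho n. \tag{11}$$
For the last step, use $e^{-q^2/8}=\rho/n$ when $z\cdot z'\le1/2$. Otherwise use $q^2/4\ge3$ and the inequality $e^{-3(1-y)}\le y^2$ on $[1/2,1]$.

Now put $v_j=|F|\psi_j(\theta)$, with $v_j=0$ where $F=0$, and let $V=(v_j)_j$. The $v_j$ have disjoint supports in $Y$. By (5), (9) and (11),
$$\mathbb E\sum_j\|v_j\|^2\ge(1-\rho)n,\qquad\mathbb E\sum_j\|v_j\|^4\le(1+\rho)n .$$
If $|F(x)|\ge|F(y)|>0$, then $|F(y)|\,|\theta(x)-\theta(y)|\le|F(x)-F(y)|$ and
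$$|V(x)-V(y)|\le|F(x)-F(y)|+|F(y)|\,|\Psi(\theta(x))-\Psi(\theta(y))| .$$
If $F(y)=0$, the first term alone is a bound. So (10) gives $\mathbb E\,\mathcal E(V)\le\rho Sn$, where
$$S=(2+10q^2/\rho^2)\,\sigma/\rho\le C\sigma\log(n+1).$$

For each $j$,
$$\mathbf 1\big[\mathcal E(v_j)<S\|v_j\|^2\big]\ \ge\ 2\|v_j\|^2-\|v_j\|^4-2\mathcal E(v_j)/S.$$
Indeed, the right side is always at most $1$, and it is nonpositive when the indicator vanishes. Summing, the expected number of $j$ with $\mathcal E(v_j)<S\|v_j\|^2$ is at least $(1-5\rho)n=(1-\varepsilon)n$. Choose an outcome with at least this many, and take the supports of those $v_j$. ∎

### 3.5. Proof of Theorem 5

Choose the largest $m\in\{0,\dots,k\}$ for which there are atoms $\Omega_1,\dots,\Omega_m$ with
$$\lambda(\Omega_i\cap\Omega_j)\ge L\qquad(i\ne j).$$
Put $r=k-m$. Lemma 6 gives disjoint indivisible sets $\Omega'_i\subset\Omega_i$ with $\lambda(\Omega'_i)<b$. If $r=0$, take $B_i=\Omega_i'$, and we are done.

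Let $r\ge1$. Apply Lemma 7 to the sets $\Omega_i'$ to obtain $B_i$ and $Y$.

The set $Y$ contains no atom. Indeed, suppose $\Omega\subset Y$ were one. Then $\Omega\cap\Omega_i$ and $B_i$ are disjoint subsets of the indivisible set $\Omega_i$, and $\lambda(B_i)<L$. So $\lambda(\Omega\cap\Omega_i)\ge L$ for every $i$, contradicting the choice of $m$.

Put $n=\lceil(1-\varepsilon)r\rceil$ and $n'=\lceil(1+\delta)n\rceil\le2r$. Lemmas 7 and 8 give $N_Y(2L)\ge n'$. By Lemma 9, $Y$ contains at least
$$(1-\varepsilon)n'\ge(1-\varepsilon)^2(1+4\varepsilon)r\ge(1+\varepsilon)r$$
disjoint sets with Dirichlet eigenvalue less than $CL\log(r+1)$. Their number is an integer, so it is at least $r+p$. This proves part 1.

The same estimate shows $n'\ge r+p$. By (3), $N_X(4L)\ge m+n'\ge k+p$. This proves part 2. ∎

### 3.6. Proof of Theorem 2

Theorem 5 gives at least $k$ disjoint sets, so
$$\Lambda_k\le C_0t\max\{1,\log(r+1)\}.$$
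Use $r\le k$ and let $t\downarrow\lambda_k$ to get the first bound.

Set $K=2C_0$. If $\lambda_l>K\lambda_k$, take $\lambda_k<t<\lambda_l/K$. Then $\lambda_{k+p}<C_0t<\lambda_l$, so
$$\varepsilon r\le p<l-k. \tag{12}$$
Thus $\log(r+1)\le C\log(l-k+1)$. Letting $t\downarrow\lambda_k$ gives the second bound. ∎

## 4. From Dirichlet eigenvalues to cuts

This section adapts the step-approximation argument of [KLLOT]. We choose the breakpoints by the Borsuk–Ulam theorem, as in the Hobby–Rice theorem [HR].

Let $u\ne0$ be bounded, and let $J$ be a compact interval containing $0$ and the range of $u$. An **$n$-zigzag** is a continuous function $\psi:J\to\mathbb R$ with at most $n$ linear pieces, each of slope $\pm1$.

**Lemma 10.** *Suppose that every non-null set $\{u>\tau\}$ or $\{u<-\tau\}$ with $\tau>0$ has $\phi\ge h$. Put $R=\mathcal E(u)/\|u\|^2$.*

1. *We have $h\le\sqrt{2R}$.*
2. *If $\sigma>0$ and some $n$-zigzag satisfies $\sigma\|\psi(u)\|^2\le\mathcal E(u)$, then $h\le n(1+\sqrt{8/\sigma})R$.*
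3. *For every subspace $H\subset L^2(\nu)$ with $\dim H\le n-1$, some $n$-zigzag satisfies $\psi(u)\perp H$.*

*Proof.* Let $G$ be continuous and strictly increasing on $J$, with $G(0)=0$. Integrating over the level sets of $G(u)$, as in the co-area formula, gives
$$h\int|G(u)|\,d\nu\le\frac12\iint|G(u(x))-G(u(y))|\,d\eta. \tag{13}$$

For part 1, take $G(\tau)=\tau|\tau|$. By Cauchy–Schwarz, the right side of (13) is at most $\sqrt{2\mathcal E(u)}\,\|u\|$.

For part 2, take $G(\tau)=\int_0^\tau|\psi|$. On an interval of length $\ell$ where $\psi$ is linear, $\int|\psi|\ge\ell^2/4$. Hence $|G(\tau)|\ge\tau^2/(4n)$. Since $|\psi|$ is $1$-Lipschitz,
$$|G(\tau)-G(\tau')|\le|\tau-\tau'|\,\frac{|\psi(\tau)|+|\psi(\tau')|}2+\frac{|\tau-\tau'|^2}4 .$$
So (13) and Cauchy–Schwarz give
$$\frac{h\|u\|^2}{4n}\le\sqrt{\frac{\mathcal E(u)}2}\,\|\psi(u)\|+\frac{\mathcal E(u)}4\le\Big(\frac1{\sqrt{2\sigma}}+\frac14\Big)\mathcal E(u).$$

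For part 3, let $z\in S^{n-1}$ and split $J$ into consecutive intervals of lengths $|J|z_i^2$. Let $\psi_z$ vanish at $0$ and have slope $\operatorname{sign}z_i$ on the $i$-th interval. The orthogonal projection of $\psi_z(u)$ onto $H$ is a continuous odd function of $z$. By the Borsuk–Ulam theorem, it has a zero. ∎

Write $h(\Omega)=\inf\{\phi(A):A\subset\Omega,\ \nu(A)>0\}$. For non-null $\Omega$, apply Lemma 10 to bounded $u\in L^2(\Omega)$ with $R\to\lambda(\Omega)$. Part 1 gives $h(\Omega)\le\sqrt{2\lambda(\Omega)}$, and hence
$$h_k\le\sqrt{2\Lambda_k}. \tag{14}$$

Now suppose $N_\Omega(\sigma)<\infty$, and let $H$ be the spectral subspace of $L^2(\Omega)$ for $[0,\sigma)$. The zigzag constructed in part 3 has $\psi(0)=0$, so $\psi(u)\in L^2(\Omega)$. Therefore $\sigma\|\psi(u)\|^2\le\mathcal E(\psi(u))\le\mathcal E(u)$, and part 2 gives
$$h(\Omega)\le\big(N_\Omega(\sigma)+1\big)\big(1+\sqrt{8/\sigma}\big)\lambda(\Omega). \tag{15}$$

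**Proof of Theorem 1.** If $\lambda_l\le K\lambda_k$, then (14) and Theorem 2 give
$$h_k\le C\sqrt{\lambda_k\log k}\le C\sqrt{K\log k}\;\lambda_k/\sqrt{\lambda_l}.$$

Suppose now that $\lambda_l>K\lambda_k$. Put $d=l-k\ge1$ and $\sigma=\lambda_l/2\le1$. Apply Theorem 5 with $\lambda_k<t<\lambda_l/K$. By (12), $r<d/\varepsilon$.

Since $\lambda(B_i)<C_0t<\sigma$, each $N_{B_i}(\sigma)$ is at least $1$. Also $N_X(2\sigma)\le l-1$. So (3) gives
$$\sum_{i=1}^{k-r}\big(N_{B_i}(\sigma)-1\big)+\sum_{j=1}^{r+p}N_{D_j}(\sigma)\le d+r-1\le\frac{2d}\varepsilon. \tag{16}$$
In particular $N_{B_i}(\sigma)+1\le Cd$. By (15),
$$h(B_i)\le Cd\,t/\sqrt{\lambda_l}.$$

If $r\ge1$, discard the $p$ sets $D_j$ with the largest values of $N_{D_j}(\sigma)$. By (16), each of the remaining $r$ sets satisfies
$$N_{D_j}(\sigma)+1\le\frac{2d}{\varepsilon p}+1\le\frac{Cd}r .$$
For these sets, (15) gives
$$h(D_j)\le C\,\frac dr\cdot\frac{t\log(r+1)}{\sqrt{\lambda_l}}\le\frac{Cd\,t}{\sqrt{\lambda_l}}.$$

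We now have $k$ disjoint sets $\Omega$ with $h(\Omega)\le Cd\,t/\sqrt{\lambda_l}$, so $h_k$ obeys the same bound. Let $t\downarrow\lambda_k$. ∎

**Proof of Proposition 4.** The upper bound was proved in Section 2. Take a bounded nonzero $f\perp\mathbf 1$ with Rayleigh quotient close to $\lambda_2$, and subtract a median to obtain $u$. Then $\mathcal E(u)=\mathcal E(f)$ and $\|u\|\ge\|f\|$. The level sets in Lemma 10 have at most half the total volume, so the lemma applies with $h=h_2$. Part 1 gives the first lower bound.

Let $H$ be the orthogonal complement of $\mathbf 1$ in the spectral subspace for $[0,\lambda_l)$. Then $\dim H\le l-2$. Part 3 gives an $(l-1)$-zigzag with $\psi(u)\perp H$. After adding a constant to $\psi$, we also have $\psi(u)\perp\mathbf 1$. Thus $\lambda_l\|\psi(u)\|^2\le\mathcal E(u)$, and part 2 gives the second lower bound. ∎

## 5. Optimality: proof of Theorem 3

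We use step-graphon versions of two standard examples, the noisy cube [LOT] and the cycle [KLLOT]. A measurable set may contain only part of a step, so we verify the cut bounds directly.

**The noisy cube.** Let $\zeta=1/(2\log k)$ and $\varrho=1-\zeta\in(0,1)$. Take $2^k$ equal steps indexed by $\{\pm1\}^k$, with $W(x,y)$ proportional to $\prod_i(1+\varrho x_iy_i)$. The coordinate functions show that $\lambda_k\le\zeta$. Since $W$ is bounded below by a positive constant, $\lambda_k>0$.

Among any $k$ disjoint non-null sets, some set $A$ has Lebesgue measure $\alpha\le1/k$. Let $f:\{\pm1\}^k\to[0,1]$ record its density in each step. Bonami's hypercontractive inequality [B] says that the noise operator $\mathsf T_\varrho$ satisfies $\langle f,\mathsf T_\varrho f\rangle\le\|f\|_{1+\varrho}^2$ for the uniform probability measure. Hence
$$1-\phi(A)=\frac{\langle f,\mathsf T_\varrho f\rangle}{\alpha}\le\alpha^{\frac2{1+\varrho}-1}\le k^{-\zeta/2}=e^{-1/4}.$$
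So $h_k>1/5$. For every $l\ge k$, using (14) for the second estimate,
$$\frac{h_k\sqrt{\lambda_l}}{\lambda_k}\ge\frac{h_k}{\sqrt{\lambda_k}}\ge\frac{\sqrt{2\log k}}5,\qquad \Lambda_k\ge\frac{h_k^2}2\ge\frac{\lambda_k\log k}{25}.$$

**A cycle with isolated blocks.** If $l-k\le2$, the previous example suffices. Otherwise let $n=l-k+1$, and take $l-1$ equal steps. Put $W=1$ on the diagonal squares of $k-2$ of the steps. Arrange the other $n$ steps in a cycle, with $W=1/2$ between neighbours. Put $W=0$ elsewhere.

This graphon is regular and has $k-1$ components. Its adjacency operator has rank at most $l-1$. Therefore
$$0<\lambda_k\le1-\cos(2\pi/n)\le2\pi^2/n^2,\qquad\lambda_l\ge1.$$

Among any $k$ disjoint non-null sets, some set $A$ occupies at most half of every component. Its part in an isolated block, if non-null, has $\phi\ge1/2$.

Suppose its part in the cycle has densities $a_i$, with mean $\alpha\in(0,1/2]$. Let $\xi_i$ be independent Bernoulli variables with means $a_i$. This part has
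$$\phi=\frac1{2n\alpha}\sum_{i\in\mathbb Z/n}\mathbb P(\xi_i\ne\xi_{i+1})\ge\frac{\mathbb P(\text{the }\xi_i\text{ are not all equal})}{n\alpha}\ge\frac{\alpha(1-\alpha)}{n\alpha}\ge\frac1{2n}.$$
The second inequality uses distinct indices $i,j$ with $a_i\ge\alpha\ge a_j$. Hence $h_k\ge1/(2n)$, and
$$h_k\sqrt{\lambda_l}/\lambda_k\ge n/(4\pi^2).$$

To make the example connected, replace $W$ by $(1-\tau)W+\tau$. As $\tau\downarrow0$, the Laplacian converges in operator norm, so $h_k$, $\lambda_k$ and $\lambda_l$ converge. The better of the two examples proves Theorem 3 for graphons.

**Graphings.** Both examples are now regular step graphons with positive values. Replace each step by $N$ vertices, and join distinct vertices independently with the corresponding probability. By standard concentration estimates, the following hold with probability tending to one as $N\to\infty$:

* the graph is connected;
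* all degrees are $1+o(1)$ times their expectations;
* the adjacency matrix is within $o(N)$ of its expectation in operator norm.

The bounds above on $h_k$, $\lambda_k$ and $\lambda_l$ therefore persist up to $o(1)$, and (14) again bounds $\Lambda_k$ from below. A finite connected graph is a connected graphing [KM, §1]. This completes the proof. ∎
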